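\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Av}{Av}
\begin{document}

\title{\textbf{Remarks about the Gaussian theory of Goldstone modes:
a proof without reflection positivity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gaussian theory of Goldstone modes is examined for the classical
$XY$ model with general ferromagnetic couplings, which need not be
reflection positive. On any weighted graph with uniformly positive
magnetization, we bound the transverse correlations of nonnegative test
functions above and below by the Gaussian ones. For translation--invariant
couplings with a finite second moment in $d\ge3$ dimensions, this gives the
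exponent $\lambda_\perp=2$ at every temperature below $T_c$. At all but
countably many of these temperatures, the transverse field converges to a
Gaussian free field, massless in zero external field and massive in a small one.
\end{abstract}

\section{Introduction}

Below the critical temperature $T_c$, the transverse correlation function of
an $O(n)$ ferromagnet is expected to diverge as
$G_\perp(k)\simeq a\,k^{-\lambda_\perp}$ at $k\to0$. The perturbative
renormalization group (RG) theory~\cite{Law} predicts Gaussian fluctuations
and $\lambda_\perp=2$. Kaupu\v{z}s~\cite{K,K3} has argued instead that
$d/2<\lambda_\perp<2$ for $2<d<4$. He observes that spin--wave theory controls
the limit $T\to0$ at fixed $k$, whereas one needs $k\to0$ at fixed $T$. He also
finds an apparent conflict between $\lambda_\perp=2$ and the behavior of the
$XY$ model ($n=2$) near two dimensions.

The objection about the limits is fair, but the conclusion is false. For
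nearest--neighbor couplings it is already excluded by the infrared
bound~\cite{FSS}. That bound, however, rests on reflection positivity, which a
generic change of the couplings destroys, and it determines neither the
amplitude nor the law of the fluctuations. Here we treat the $XY$ model with
general ferromagnetic couplings. We take the long--wave limit at a fixed
temperature, which may be arbitrarily close to $T_c$, and prove that it is Gaussian.

\section{The rigorous analysis}

We study unit spins $S_x=e^{i\theta_x}=\sigma_x+i\pi_x$ on a countable set of
sites, with
\begin{equation}\label{H}
H/T=-\beta\sum_{e=\{x,y\}}J_e\cos(\theta_x-\theta_y)-\sum_xh_x\cos\theta_x ,
\end{equation}
where $J_e\ge0$, $\sum_yJ_{xy}<\infty$ and $h_x\ge0$. We fix $\theta=0$ outside
a finite set $V$ and let $V$ exhaust all sites. For an integer vector $a$ of
finite support, $\av{\cos a\cdot\theta}$ is nonnegative, increases with $\beta$
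and $h_x$, and decreases with $V$~\cite{Gin}. Hence the limit state exists. Put
\begin{gather*}
M_x=\av{\sigma_x},\qquad G(x,y)=\av{\pi_x\pi_y},\\
P(x,y)=\av{\sigma_x\sigma_y}=M_xM_y+G_\parallel(x,y).
\end{gather*}
A semicolon denotes a covariance, $\pi(f)=\sum_xf_x\pi_x$, and
$G(f,g)=\av{\pi(f)\pi(g)}$. The Gaussian counterpart of $G(g,g)$ is
\[
\|g\|_{-1}^2=\sup_U\frac{(\sum_xg_xU_x)^2}{\mathcal E(U)},\qquad
\mathcal E(U)=\sum_{\{x,y\}}J_{xy}(U_x-U_y)^2,
\]
with $U$ of finite support. Replacing $U$ by $|U|$ shows that $\|g\|_{-1}$
is increasing in $g\ge0$.

\begin{theorem}\label{T1}
Let $h=0$, and suppose that $M_x\ge m>0$ for all $x$ at $\beta=\beta_0$. For
every $\beta>\beta_0$ and every $g\ge0$ of finite support,
\[
\frac{m^2}{\beta}\,\|g\|_{-1}^2\le G(g,g)\le
\frac{C(m)}{\beta-\beta_0}\,\|g\|_{-1}^2 ,
\]
where $C(m)$ depends only on $m$.
\end{theorem}

For the main result the sites form $\Z^d$, and we assume that
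\begin{equation}\label{J}
\begin{gathered}
d\ge3,\qquad J_{xy}=J(x-y),\qquad \sum_x|x|^2J(x)<\infty,\\
\text{the support of $J$ generates }\Z^d .
\end{gathered}
\end{equation}
In a uniform field $h$ we write $M(h)$ and $G_h$, and
$G_\perp(k,h)=\sum_xG_h(0,x)e^{ik\cdot x}$. Let $M=M(0)$. Then $M(h)\downarrow M$
as $h\downarrow0$, because the decreasing limits in $h$ and $V$ commute. The
threshold $\beta_c=\inf\{\beta:M>0\}$ is finite, by~\cite{FSS} and comparison
with a nearest--neighbor model on a sublattice. For $f\in C_c(\R^d)$ put
\[
\Phi_L(f)=L^{-(d+2)/2}\sum_xf(x/L)\,\pi_x .
\]

\begin{theorem}\label{T2}
Assume~\eqref{J}. There are a countable set $\mathcal N$ and positive definite
matrices $\rho=\rho(\beta)$, nondecreasing in $\beta$, such that the following
holds for $\beta\in(\beta_c,\infty)\setminus\mathcal N$.
\begin{enumerate}
\item[(i)] For every $K$, uniformly in $|k|^2\le Kh$ as $h\downarrow0$,
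\[
G_\perp(k,h)=\frac{M^2}{Mh+k\cdot\rho k}\,(1+o(1)).
\]
\item[(ii)] Let $\omega\ge0$ and $h=\omega/L^2$, so that $\omega=0$ is the case
of zero field. As $L\to\infty$, the variables $\Phi_L(f)$ converge, jointly in
law and in covariance, to the centered Gaussian field with variance
\[
W_\omega(f)=\int\frac{M^2\,|\hat f(k)|^2}{M\omega+k\cdot\rho k}\,
\frac{d^dk}{(2\pi)^d}.
\]
\item[(iii)] If $d=3$, the susceptibility $\chi(h)=\sum_xG_\parallel(0,x)$ satisfies
\[
\liminf_{h\downarrow0}\sqrt h\,\chi(h)\ge\frac{M^{3/2}}{16\pi\sqrt{\det\rho}} .
\]
\end{enumerate}
\end{theorem}

The earlier results known to us use reflection positivity or a low temperature.
The former gives the infrared bounds~\cite{FSS,FILS}, two--sided bounds on the
transverse correlations of the nearest--neighbor $XY$ model~\cite{BFLLS}, and
rotation invariance of scaling limits~\cite{Qiu}. At sufficiently low
temperature, the transverse asymptotics is known for $n$--vector models by a
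rigorous RG method~\cite{BO} and for the Villain model by
homogenization~\cite{DW}. Long--range order at low temperature has also been
proved without reflection positivity in~\cite{GS}. The lower bound in
Theorem~\ref{T1} is Bogoliubov's inequality~\cite{Mer}, and (iii) follows
from (i) by the inequality of~\cite{DN}, as in~\cite{LPe}. The new statements
are the upper bound in Theorem~\ref{T1}, and (i) and (ii).

Under~\eqref{J}, Theorem~\ref{T1} says that the transverse magnetization of a
cube of side $L$ has variance of order $L^{d+2}$. Thus $\lambda_\perp=2$ is the
only possible exponent at every $\beta>\beta_c$. The theorem also covers
effective dimensions close to two. For example, $J(x)=|x|^{-2-\alpha}$ on
$\Z^2$ with $0<\alpha<2$ has spectral dimension $4/\alpha$ and orders at low
temperature~\cite{KP}. The conflict found in~\cite{K} comes from assuming that
the amplitude $a$ cannot tend to zero at a fixed temperature as $d\to2$. But the
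amplitude contains the factor $M^2$, and Bogoliubov's inequality gives
$M^2\le\beta/\|\delta_0\|_{-1}^2$. A divergence of the Gaussian integral
$\|\delta_0\|_{-1}^2$ therefore forces $M\to0$, and does not by itself force
$T_c\to0$.

Our proofs use the duplicate variables of Ginibre~\cite{Gin}, with rotated
fields as in~\cite{MMP}. That the energy controls other correlations, and that
countably many temperatures may be exceptional, is familiar
from~\cite{Leb,MMP,Pf}. Integrating such an inequality in $\beta$ is the method
of~\cite{LPf} for the Ising surface tension. We first derive a Riccati
inequality in $\beta$, which proves Theorem~\ref{T1}. Next we prove a
quantitative form of the conservation of the modulus, postulated in~\cite{PaPo}.
It yields an approximate resolvent equation in $h$, whose errors are summable
over the scales.

\paragraph{Duplicate variables.}
Let $\mu$ be the state~\eqref{H} in a finite volume. Let $\nu$ be a state in the
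same volume with $\beta'\le\beta$ and field terms $h'_x\cos(\theta_x-\alpha_x)$,
where $0\le h'_x\le h_x$. We say that $\mu$ dominates $\nu$. Write independent
samples of $\mu$ and $\nu$ as $\theta=\phi-\psi$ and $\theta'=\phi+\psi$. This
substitution preserves the uniform measure. Apply the identity
\[
u\cos(A-B)+u'\cos(A+B)=(u+u')\cos A\cos B+(u-u')\sin A\sin B
\]
to each term, taking $A=\phi_x-\alpha_x/2$ and $B=\psi_x-\alpha_x/2$ in the
field terms. The joint weight becomes $\sum_jc_jF_j(\phi)F_j(\psi)$ with
$c_j\ge0$. Hence
\[
[F,F']=\mathbb E\,F(\phi)F'(\psi)
\]
is a symmetric positive semidefinite form. Let $\|\cdot\|$ be its seminorm.
Abbreviate $\mu(a)=\mu(\cos a\cdot\theta)$, and likewise for $\nu$. The
product--to--sum formulas and the symmetry of $\mu$ under $\theta\to-\theta$ give
\begin{align}
2\|\sin(a\cdot\phi-\gamma/2)\|^2&=\mu(a)-\nu(\cos(a\cdot\theta-\gamma)),\label{f1}\\
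2[\sin a\cdot\phi,\ \sin(a+2b)\cdot\phi]&=\mu(a+b)\nu(b)-\nu(a+b)\mu(b),\label{f2}\\
[\sin2\phi_x,\ \sin2\phi_y]&=(P_\mu G_\nu-G_\mu P_\nu)(x,y).\label{f3}
\end{align}
By~\eqref{f1}, $|\nu(S_x)|\le\mu(\sigma_x)$ and $\Delta(a):=\mu(a)-\nu(a)\ge0$.
By~\eqref{f2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{ratio}
\left|\frac{\Delta(a+b)}{\mu(a+b)}-\frac{\Delta(b)}{\mu(b)}\right|
\le\frac{\sqrt{\Delta(a)\,\Delta(a+2b)}}{\mu(a+b)\,\mu(b)} .
\end{equation}
For $e=\{x,y\}$ let $\Delta_e=\Delta(\delta_x-\delta_y)$. If $\beta'=\beta$, the
partition functions satisfy
\begin{equation}\label{dZ}
\partial_\beta\log(Z_\mu/Z_\nu)=\sum_eJ_e\Delta_e\ge0 .
\end{equation}

Now let $\nu=\mu$. Then $\|\cos a\cdot\phi\|^2=\mu(a)$ and
$[\cos(a+b)\cdot\phi,\cos(a-b)\cdot\phi]=\mu(a)\mu(b)$. This gives the
inequality of~\cite{DN} in the form
\begin{equation}\label{DN}
\mu(a+b)\,\mu(a-b)\ge\mu(a)^2\mu(b)^2 .
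\end{equation}
For monomials $\pi_A$, $\pi_B$ and $\sigma_B$, with repeated sites allowed, one
has~\cite{Mon,Dun}
\begin{equation}\label{GKS}
\av{\pi_A\sigma_B}\ge0,\qquad\av{\pi_A;\pi_B}\ge0,\qquad\av{\pi_A;\sigma_x}\le0 .
\end{equation}
So $G$ is nonnegative and decreases with the fields. Moreover,
\begin{equation}\label{GG}
G(x,z)G(z,y)\le G(x,y),\qquad 0\le G_\parallel\le G .
\end{equation}
The first inequality follows from~\eqref{GKS} and $\pi_z^2=1-\sigma_z^2$. For
the second, note that $G_\parallel(x,y)=2\|\sin\phi_x\sin\phi_y\|^2$ and
\[
(G-G_\parallel)(x,y)=2[\sin\phi_x\sin\phi_y,\ \cos(\phi_x+\phi_y)].
\]
Each $F_j$ is now a product of factors $\cos(\phi_u-\phi_v)$ and $\cos\phi_u$.
It has nonnegative coefficients both as a Fourier series and as a polynomial in
the $\cos\phi_u$ and $\sin\phi_u$. Hence its integrals against
$\cos(\phi_x+\phi_y)$ and $\sin\phi_x\sin\phi_y$ are nonnegative.

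Finally, integration by parts with $\sum_{y\in V}\partial/\partial\theta_y$ and
with $\sum_yU_y\,\partial/\partial\theta_y$ gives the Ward and Bogoliubov
inequalities
\begin{gather}
\sum_yG(x,y)h_y\le M_x,\label{ward}\\
\Big(\sum_xg_xU_xM_x\Big)^2\le G(g,g)\Big(\beta\mathcal E(U)+\sum_xh_xM_xU_x^2\Big).
\label{bog}
\end{gather}
In~\eqref{ward} a nonnegative boundary term has been dropped. All these
inequalities pass to infinite volume.

\paragraph{Proof of Theorem~\ref{T1}.}
The lower bound follows from~\eqref{bog}. For the upper bound, take a finite
$V$ containing the support of $g\ne0$, and let a dot denote $\partial_\beta$.
For $\beta\ge\beta_0$ we have $M_x\ge m$ and $m^2\le P\le1$. Constants in this
proof depend only on $m$. Define, entry by entry,
\[
\Gamma=G/P,\qquad D=G\dot P-P\dot G=-P^2\dot\Gamma,\qquad q_x=\av{\sigma_x^2}.
\]
Since $P+G=1$ on the diagonal, $D(x,x)=\dot q_x$.

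Use the form with $\nu=\mu$. For $e=\{y,z\}$ put
$F_{x,e}=\sin2\phi_x\,\sin(\phi_y-\phi_z)$. Returning to the variables
$\theta,\theta'$, one finds
\begin{align*}
\sum_eJ_e\,[F_{x,e},F_{x',e}]&=D(x,x'),\\
[F_{x,e},\cos(\phi_y+\phi_z)]
&=\mathbb E\sin(\theta_x+\theta'_x)\sin(\theta_y-\theta'_z)\\
&=G(x,y)P(x,z)-P(x,y)G(x,z)=:t_e(x).
\end{align*}
Since $\|\cos(\phi_y+\phi_z)\|\le1$, every real vector $v$ satisfies
\begin{equation}\label{key}
D(v,v)\ge\sum_eJ_e\Big(\sum_xv_xt_e(x)\Big)^2 .
\end{equation}
In particular $D$ is positive semidefinite, and
\begin{equation}\label{diag}
|D(x,x')|\le\sqrt{\dot q_x\dot q_{x'}},\qquad
\sum_eJ_e|t_e(x)t_e(x')|\le\sqrt{\dot q_x\dot q_{x'}} .
\end{equation}

If $P(x,y)$ were equal to $M_xM_y$, then~\eqref{key} would be a Riccati
inequality for $\Gamma$. We absorb the difference into an integrating factor.
For a constant $A>0$ put
\begin{gather*}
w_x=g_xe^{-Aq_x},\qquad v_x=w_x/M_x^2,\qquad U=\Gamma w,\qquad X=\Gamma(w,w),\\
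Y=\sum_{x,x'}w_xw_{x'}\,\Gamma(x,x')\,(\dot q_x+\dot q_{x'}).
\end{gather*}
By~\eqref{GG}, $0\le P(x,y)-M_xM_y\le G(x,y)\le\Gamma(x,y)$. Together
with~\eqref{diag} this gives
\begin{equation}\label{Xdot}
-\dot X=AY+\sum_{x,x'}w_xw_{x'}\frac{D(x,x')}{P(x,x')^2}\ge D(v,v)+(A-C)Y .
\end{equation}
Next, $\Gamma(x,y)-\Gamma(x,z)=t_e(x)/(P(x,y)P(x,z))$, so that
\[
|U_y-U_z|\le m^{-2}\Big|\sum_xv_xt_e(x)\Big|
+C\sum_xw_x|t_e(x)|\,\big(G(x,y)+G(x,z)\big).
\]
Bound the square of the right side by three times the sum of the squares of its
three parts, and sum over $e$ with weights $J_e$. In the last two parts use
$G(x,y)G(x',y)\le G(x,x')$ and then~\eqref{diag}. The result is
\[
\mathcal E(U)\le3m^{-4}D(v,v)+CY .
\]
For $A$ large enough, \eqref{Xdot} therefore gives
\[
-\dot X\ge\frac{m^4}{3}\,\mathcal E(U)\ge\frac{m^4X^2}{3\|g\|_{-1}^2},
\]
since $X=\sum_xw_xU_x$ and $0\le w\le g$. Integrating the derivative of $1/X$
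yields $X\le3m^{-4}\|g\|_{-1}^2/(\beta-\beta_0)$. As $G(g,g)\le e^{2A}X$, the
theorem follows. \qed

\medskip
From now on we assume~\eqref{J} and let $\beta$ vary in a compact interval
$I\subset(\beta_c,\infty)$. Constants may depend on $d$, $J$, $I$ and the
exponents chosen below. The function
$\varepsilon(k)=\sum_xJ(x)(1-\cos k\cdot x)$ is comparable to $|k|^2$ on
$[-\pi,\pi]^d$. Split the integral
$\|g\|_{-1}^2=(2\pi)^{-d}\int|\hat g|^2/\varepsilon$ at
$|k|^d=\|g\|_2^2/\|g\|_1^2$. Theorem~\ref{T1} then gives
\begin{equation}\label{nash}
G_0(g,g)\le C\|g\|_1^{4/d}\|g\|_2^{2-4/d}\qquad(g\ge0).
\end{equation}
In particular $G_0(1_A,1_A)\le C|A|^{1+2/d}$. It follows that
\begin{equation}\label{IR}
\sum_{|x|\le R}G_0(0,x)\le CR^2\quad(R\ge1),\qquad\lim_{x\to\infty}G_0(0,x)=0 .
\end{equation}
For the first claim take $A$ to be a ball of radius $2R$. For the second, if
$G_0(0,x)\ge c$ on $A$, then $G_0(1_A,1_A)\ge c^2|A|^2$ by~\eqref{GG}, which
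bounds $|A|$.

For $h>0$, inequalities~\eqref{ward} and~\eqref{bog} give
\begin{equation}\label{bogk}
\frac{M(h)^2}{hM(h)+\beta\varepsilon(k)}\le G_\perp(k,h)\le\frac{M(h)}h .
\end{equation}
Thus $p_h(x)=hG_h(0,x)/M(h)$ is a symmetric probability distribution, and
$1-\hat p_h(k)\le C|k|^2/h$. Let $G^{h,\Lambda}$ refer to the infinite--volume
state with field $h$ on a finite cube $\Lambda$ and no field elsewhere. Then
$G_h\le G^{h,\Lambda}\le G_0$. By~\eqref{ward},
$h\sum_{y\in\Lambda}G^{h,\Lambda}(x,y)\le M(h)=h\sum_yG_h(x,y)$, and so
\begin{equation}\label{l1}
\sum_{y\in\Lambda}\big(G^{h,\Lambda}-G_h\big)(x,y)\le\sum_{y\notin\Lambda}G_h(x,y).
\end{equation}

\paragraph{Complex fields.}
Write the field terms, including those produced by the boundary condition, as
$\frac12(h_x^+S_x+h_x^-\bar S_x)$. A longitudinal field $h$ and a transverse
field $\tilde h$ correspond to $h^\pm=h\mp i\tilde h$. The Lee--Yang theorem for
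plane rotators~\cite{Dun2,LS} states that the partition function of a finite
ferromagnet does not vanish if $\re h_x^\pm>0$ for all $x$. Hurwitz's theorem
allows us to include fixed fields with $\re h_x^\pm\ge0$, and to take the
infinite--volume limit. We need two standard consequences, the second of which
is due to Newman~\cite{New}.

\begin{lemma}\label{LY}
Consider a state~\eqref{H}.
\begin{enumerate}
\item[(a)] Let $h_x=h>0$ on a finite set $\Lambda$, and change these fields to
$h_x^\pm=h(1+\zeta_x^\pm)$. For $x\in\Lambda$, the averages $\av{S_x}$ and
$\av{\bar S_x}$ are analytic in $\|\zeta\|_\infty<1$, and bounded by $7$ in
$\|\zeta\|_\infty\le3/4$.
\item[(b)] For $f\ge0$ of finite support and real $z$,
$\av{e^{z\pi(f)}}\le e^{z^2G(f,f)/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to work in finite volume.

(a) A shift of the $\theta_x$ contour shows that $Z$, as a function of
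$w=h_x^+$, is bounded by $Ce^{C\sqrt{|w|}}$. Hence
$\av{S_x}=2\partial_w\log Z=2\sum_j(w-w_j)^{-1}$, where the zeros $w_j$ have
$\re w_j\le0$. So $\re\av{S_x}\ge0$ in the polydisc. At $\zeta=0$ this average
lies in $[0,1]$, and Carath\'eodory's inequality bounds it by
$(1+\|\zeta\|_\infty)/(1-\|\zeta\|_\infty)$. The same holds for $\bar S_x$.

(b) Let $|\arg z|<\gamma<\pi/2$. Rotating all spins in $V$ by $\gamma$ turns the
fields $h_x\mp izf_x$ into $e^{\pm i\gamma}(h_x\mp izf_x)$, which have
nonnegative real parts. So the even function $\av{e^{z\pi(f)}}$, which is of
exponential type, has only imaginary zeros. It equals $\prod_j(1+z^2/z_j^2)$
with real $z_j$ and $\sum_jz_j^{-2}=G(f,f)/2$.
\end{proof}

\paragraph{Conservation of the modulus.}
Partition a cube $\Lambda$ into boxes $B$ with sides between $\ell$ and $2\ell$.
Let $S_B$ be the mean spin in $B$, and let $\Av_B$ denote the average with
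weights $|B|/|\Lambda|$.

\begin{lemma}\label{block}
Let $\mu$ dominate $\nu$ at the same $\beta\in I$, and put
$E=|\Lambda|^{-1}\sum_eJ_e\Delta_e$, where the sum runs over all edges. For
every $\eta\in(0,1)$,
\[
\Av_B\big(\mu(|S_B|^2)-\nu(|S_B|^2)\big)\le C(\ell^2E)^{1-\eta}.
\]
If the fields of $\mu$ vanish outside $\Lambda$ and are at most $2h$, then
$\int_IE\,d\beta\le8h$.
\end{lemma}

\begin{proof}
The last claim follows from~\eqref{dZ}, the bound
$|\log(Z_\mu/Z_\nu)|\le4h|\Lambda|$, and Fatou's lemma.

Fix a finite generating set in the support of $J$. Two points of a box are
within distance $C_0\ell$ in the corresponding graph. Call $\delta_x-\delta_y$ a
dipole if $x,y$ are within this distance. Let $T(b)$ be the average of $\Delta$
over the translates of $b$ by the points of $\Lambda$. Let $T_n\le2$ be the
supremum of $T(b)$ over sums $b$ of at most $n$ dipoles.

For such sums $\mu(b)\ge c_n>0$. This follows by induction from~\eqref{DN},
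which gives $\mu(b\pm\delta_x)\ge\mu(b)^2M^2$. We can build $b$ from $0$ in at
most $C_0n\ell$ steps $b'\to b'+a$, where $a$ is a generating edge and $b'$ is a
sum of at most $n$ dipoles. At each step $T(a)\le CE$ and $T(a+2b')\le T_{2n+1}$.
Sum~\eqref{ratio} over the steps, average over the translates, and apply the
Cauchy--Schwarz inequality. This gives
\[
T_n\le C_n\,(\ell^2E)^{1/2}\,T_{2n+1}^{1/2}.
\]
After $j$ iterations, $T_1\le C_j(\ell^2E)^{1-2^{-j}}$. The left side in the
lemma is at most $\ell^{-d}\sum_{|z|_\infty\le2\ell}T(\delta_0-\delta_z)\le CT_1$.
\end{proof}

\begin{lemma}\label{res}
Fix $0<\tau<\frac{d-2}{d+2}$ and $\tau\le\tau'<\frac{d-2}d$. Let $0<h\le1$, let
$\Lambda$ be a cube of side at least $2h^{-2/(d+2)}$, and let $|f|\le1$ be real
and supported in $\Lambda$. Let $\mu$ be the state with field $2h$ on $\Lambda$,
and put $u=\Av_{x\in\Lambda}\mu(\sigma_x)-M$. Then
\begin{gather}
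\int_Iu\,d\beta\le Ch^{\tau'},\label{u}\\
\int_I\Big|M\,\partial_hG^{h,\Lambda}(f,f)
+\sum_{x\in\Lambda}(G^{h,\Lambda}f)_x^2\Big|\,d\beta\le C|\Lambda|\,h^{\tau-2}.
\label{R}
\end{gather}
\end{lemma}

\begin{proof}
First apply Lemma~\ref{block} with $\nu$ the state in zero field.
By~\eqref{GG} and~\eqref{nash}, $\nu(|S_B|^2)\le M^2+C\ell^{2-d}$. Also
$\mu(|S_B|^2)\ge M^2+2M(\mu(S_B)-M)$. Hence
$u\le C(\ell^2E)^{1-\eta}+C\ell^{2-d}$. Take $\ell=\lceil h^{-1/d}\rceil$ and
$\eta$ small. Jensen's inequality gives~\eqref{u}.

Now let $\nu_s$ have longitudinal field $h$ and transverse field $shf_x$ on
$\Lambda$. Consider the mean squared modulus of its magnetization,
\[
N(s)=\Av_{x\in\Lambda}\nu_s(S_x)\,\nu_s(\bar S_x).
\]
By Lemma~\ref{LY}(a), $N$ is analytic and bounded by $49$ for $|s|\le3/4$. For
real $|s|\le1/2$ the state $\mu$ dominates $\nu_s$, so $N(s)\le M^2+2u$.

For such $s$, Cauchy's estimate in the variables $\zeta_y^-$, along a direction
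with suitably chosen phases, gives
$\sum_{y\in\Lambda}|\nu_s(S_x;\bar S_y)|\le C/h$. So $S_B$ has variance at most
$C/(h\ell^d)$ under $\nu_s$. Since $\mu(|S_B|^2)\ge M^2$, Lemma~\ref{block} yields
\[
N(s)\ge\Av_B|\nu_s(S_B)|^2\ge M^2-C(\ell^2E)^{1-\eta}-C/(h\ell^d).
\]
With $\ell=\lceil h^{-2/(d+2)}\rceil$ we obtain
\begin{equation}\label{mod}
\int_I\epsilon\,d\beta\le Ch^{(1-\eta)(d-2)/(d+2)},\qquad
\epsilon:=\int_{-1/2}^{1/2}|N(s)-M^2|\,ds .
\end{equation}

Approximate $N-M^2$ on $[-\delta,\delta]$, $\delta\le1/2$, by its Taylor
polynomial of degree $n\ge2$. Equivalence of norms on these polynomials gives
$\delta^2|N''(0)|\le C_n(\epsilon/\delta+\delta^{n+1})$. Taking $\delta$ of order
$\epsilon^{1/(n+2)}$ gives $|N''(0)|\le C_n\epsilon^{(n-1)/(n+2)}$. For large $n$
and small $\eta$, \eqref{mod} and Jensen's inequality imply
$\int_I|N''(0)|\,d\beta\le Ch^\tau$.

In the state $\nu_0$, direct differentiation gives
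\begin{gather*}
\tfrac12N''(0)=h^2\Av_{x\in\Lambda}
\Big(M_x\av{\sigma_x;\pi(f)^2}+(G^{h,\Lambda}f)_x^2\Big),\\
\partial_hG^{h,\Lambda}(f,f)=\sum_{x\in\Lambda}\av{\sigma_x;\pi(f)^2}.
\end{gather*}
Here $h^2|\av{\sigma_x;\pi(f)^2}|\le C$ by Cauchy's estimate, and
$M\le M_x\le\mu(\sigma_x)$. Replacing $M_x$ by $M$ therefore changes the first
line by at most $Cu$. This proves~\eqref{R}.
\end{proof}

\paragraph{The limit in a small field.}
Apply~\eqref{R} to $\cos k\cdot x$ and $\sin k\cdot x$ on $\Lambda$. Add the two
results, divide by $|\Lambda|$, and let $\Lambda\uparrow\Z^d$. By~\eqref{l1}, the
quadratic form tends to $G_\perp(k,h)$ and the sum of squares tends to
$G_\perp(k,h)^2$. The derivatives in $h$ also converge, by Lemma~\ref{LY}(a) and
Vitali's theorem. Moreover $\liminf u\ge M(h)-M$, because~\eqref{ward} gives
$\mu(\sigma_x)\ge h\sum_{y\in\Lambda}G_h(x,y)$. By Fatou's lemma, for all $k$
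and $0<h\le1$,
\begin{equation}\label{Rk}
\begin{gathered}
\int_I\big(r(k,h)+M(h)-M\big)\,d\beta\le Ch^\tau,\\
r(k,h):=h^2\,\big|M\partial_hG_\perp(k,h)+G_\perp(k,h)^2\big| .
\end{gathered}
\end{equation}
Put $z(k,h)=M/G_\perp(k,h)-h$. By~\eqref{bogk},
\begin{equation}\label{dz}
|\partial_hz(k,h)|\le C(1+|k|^2/h)^2\,r(k,h).
\end{equation}

Fix $\kappa\in\mathbb Q^d$; constants may now depend on $\kappa$. Set
$k_n=2^{-n}\kappa$, $h_n=2^{-(2-\tau/2)n}$, and
\[
e_n=2^{-\tau n/2}+4^nh_n\big(M(h_n)-M\big)+4^n\int_0^{h_{n-1}}r(k_n,h)\,dh .
\]
Since $4^nh_n^{1+\tau}\le2^{-\tau n/2}$, \eqref{Rk} gives
$\int_Ie_n\,d\beta\le C2^{-\tau n/2}$. So for almost every $\beta$ we have
$\sum_ne_n<\infty$ for all rational $\kappa$. Fix such a $\beta$.

For $k\in\{k_n,k_{n+1}\}$ we have $1-\hat p_{h_n}(k)\le C2^{-\tau n/2}$. Expanding
$1/\hat p_{h_n}$ gives
\[
z(k,h_n)=h_n\big(1-\hat p_{h_n}(k)\big)+O(4^{-n}e_n).
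\]
In particular $Q_n=4^nz(k_n,h_n)$ is bounded. Every symmetric probability
distribution satisfies $1-\hat p(2k)\le4(1-\hat p(k))$. Using this and
then~\eqref{dz}, we find
\[
Q_n\le4^{n+1}z(k_{n+1},h_n)+Ce_n\le Q_{n+1}+C(e_n+e_{n+1}).
\]
The errors are summable, so the limit
\begin{equation}\label{Q}
Q(\kappa)=\lim_nQ_n=\lim_n4^nh_n\big(1-\hat p_{h_n}(2^{-n}\kappa)\big)\ge0
\end{equation}
exists. By~\eqref{dz}, also $4^nz(k_n,\omega4^{-n})\to Q(\kappa)$. Hence
\begin{equation}\label{pw}
\hat p_{\omega4^{-n}}(2^{-n}\kappa)\longrightarrow\frac{\omega}{\omega+Q(\kappa)},
\end{equation}
uniformly for $\omega$ in compact subsets of $(0,\infty)$.

Shifting $n$ by one in~\eqref{pw} shows that $Q(2\kappa)=4Q(\kappa)$. The
inequality $(1-\cos s)(1-\cos t)\ge0$ and~\eqref{Q} give
\[
Q(\kappa+\kappa')+Q(\kappa-\kappa')\le2Q(\kappa)+2Q(\kappa').
\]
Applying this to the pair $\kappa\pm\kappa'$ gives the reverse inequality. So
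$Q$ obeys the parallelogram law, and $Q(\kappa)=\kappa\cdot\rho\kappa/M$ for a
matrix $\rho\ge0$. The characteristic functions $\hat p_h(\sqrt h\,\kappa)$ are
equicontinuous, since $1-\hat p_h(\sqrt h\,\kappa)\le C|\kappa|^2$. Writing
$h=\omega4^{-n}$ with $1\le\omega\le4$, we conclude that
\begin{equation}\label{plim}
\hat p_h(\sqrt h\,\kappa)\longrightarrow\frac{M}{M+\kappa\cdot\rho\kappa}
\qquad(h\downarrow0),
\end{equation}
locally uniformly on $\R^d$. This is (i).

The limit in~\eqref{plim} is the characteristic function of a law $p_*$, that of
a Gaussian vector multiplied by the square root of an independent exponential
variable. This law has exponential tails and charges every neighborhood of $0$.
Let $f$ be Riemann integrable with compact support, and let $h=\omega/L^2>0$.
Weak convergence gives
\begin{equation}\label{var}
\av{\Phi_L(f)^2}\longrightarrow\frac M\omega\iint
f(x)f(x+y/\sqrt\omega)\,dx\,p_*(dy)=W_\omega(f).
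\end{equation}
If $\rho v=0$ for a unit vector $v$, then $p_*$ is supported in $v^\perp$. The
indicator $f$ of $\{|x|\le1,\ |x\cdot v|\le\delta\}$ would then have
$W_1(f)\ge c\delta$. But~\eqref{nash} gives $W_1(f)\le C\delta^{1+2/d}$. Hence
$\rho$ is positive definite.

\paragraph{The limit in zero field.}
We must show that the limits $h\to0$ and $L\to\infty$ can be exchanged. Since
$2<\frac{d^2}{2d-2}<\frac{d+2}2$, we can choose $\tau$, $\tau'$ and $\gamma$ with
\[
2<\gamma<\tfrac{d+2}2,\qquad\gamma(1+\tau')>d,\qquad\gamma(1-\tau)<2 .
\]
Let $L=2^n$, let $f$ be the indicator of $[-L,L]^d$, and let
$\Lambda=[-KL,KL]^d$ with an integer $K\ge2$. Put $h_*=L^{-\gamma}$ and
$h=\omega/L^2$. Lemma~\ref{res} applies to $\Lambda$ for all fields in
$[h_*,1]$. We switch on the field in three steps.

\emph{From $0$ to $h_*$ on $\Lambda$.} Let $\Sigma=\sum_{x\in\Lambda}\sigma_x$.
In the state with field $t$ on $\Lambda$, Lemma~\ref{LY}(b) gives
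$\av{\pi(f)^4}\le CG_0(f,f)^2$. The variance of $\Sigma$ is
$\partial_t\av\Sigma$, so its integral over $[0,h_*]$ is at most $|\Lambda|u$,
with $u$ taken at $h_*$. By the Cauchy--Schwarz inequality,
\[
(G_0-G^{h_*,\Lambda})(f,f)=-\int_0^{h_*}\av{\Sigma;\pi(f)^2}\,dt
\le CL^{d+2}\sqrt{h_*|\Lambda|u}.
\]
By~\eqref{u}, $\int_Ih_*|\Lambda|u\,d\beta\le CK^dL^{d-\gamma(1+\tau')}$, which
is summable in $n$. So this step contributes $o(L^{d+2})$ for almost every
$\beta$ and all $K$.

\emph{From $h_*$ to $h$ on $\Lambda$.} The error in~\eqref{R}, integrated over
the fields in $[h_*,1]$ and divided by $L^{d+2}$, has $\beta$--integral at most
$CK^dL^{\gamma(1-\tau)-2}$. This is again summable. Put $g=1_\Lambda G_0f$. Since
$G^{t,\Lambda}\le G_0$, for almost every $\beta$ and all $K,\omega$ we get
\[
(G^{h_*,\Lambda}-G^{h,\Lambda})(f,f)\le h\|g\|_2^2/M+o(L^{d+2}).
\]
By~\eqref{IR}, $\|g\|_1\le CK^2L^{d+2}$. By~\eqref{nash},
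\[
\|g\|_2^4=G_0(f,g)^2\le G_0(f,f)\,G_0(g,g)\le CL^{d+2}\|g\|_1^{4/d}\|g\|_2^{2-4/d}.
\]
Hence $\|g\|_2^2\le CK^{8/(d+2)}L^{d+4}$.

\emph{From $\Lambda$ to the whole lattice.} By~\eqref{l1},
\[
(G^{h,\Lambda}-G_h)(f,f)\le CL^dh^{-1}\,p_h\big(|y|_\infty\ge(K-1)L\big).
\]

Adding the three steps and using the exponential tails of $p_*$, we obtain
\[
\limsup_{n\to\infty}L^{-d-2}(G_0-G_{\omega/L^2})(f,f)
\le C\omega K^{8/(d+2)}+C\omega^{-1}e^{-cK\sqrt\omega}.
\]
With $K=\lceil\omega^{-9/16}\rceil$, the right side tends to zero as
$\omega\downarrow0$. The kernel $G_0-G_h$ is nonnegative and increases with $h$.
So the same conclusion holds for every rescaled test function in $C_c(\R^d)$ and
all real $L\to\infty$: enclose its support in a dyadic cube of comparable size.
Since $W_\omega\to W_0$, we have proved that $\av{\Phi_L(f)^2}\to W_0(f)$ in
zero field.

\paragraph{The remaining temperatures.}
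Call $\beta$ good if the conclusions obtained so far hold at $\beta$. Almost
every $\beta>\beta_c$ is good. Rotate the uniform field by angles $t\alpha_x$ on
a finite set, and expand~\eqref{dZ} to second order in $t$. It follows that
$hM(h)\sum_x\alpha_x^2-h^2G_h(\alpha,\alpha)$ is nondecreasing in $\beta$. Taking
plane waves on large cubes, we see that
\begin{equation}\label{mono}
M(h)\,\big(1-\hat p_h(k)\big)\quad\text{is nondecreasing in }\beta .
\end{equation}
By~\eqref{plim}, the quantity $M\kappa\cdot\rho\kappa/(M+\kappa\cdot\rho\kappa)$
is nondecreasing on the good set. Letting $\kappa\to0$ shows that $\rho$ is
nondecreasing too. Extend $\rho$ monotonically to $(\beta_c,\infty)$, and let
$\mathcal N$ be the countable set where $M$ or $\rho$ is discontinuous.

Let $\beta\notin\mathcal N$. Comparison with good values on both sides,
using~\eqref{mono}, proves~\eqref{plim} at $\beta$. Hence (i) and~\eqref{var}
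hold there. In zero field and for $f\ge0$, the bound $G_0\ge G_h$ gives
$\liminf\av{\Phi_L(f)^2}\ge W_0(f)$.

For the upper bound take a good $\beta'<\beta$, mark its quantities by a prime,
and put $g=f(\cdot/L)$. The kernel~\eqref{f3} is positive semidefinite, so
\[
M'^2\,G_0(g,g)\le M^2G_0'(g,g)+\sum_{x,y}g_xg_y\,G_\parallel(x,y)\,G_0'(x,y).
\]
The last term is $o(L^{d+2})$ by~\eqref{GG} and~\eqref{IR}. Let $L\to\infty$ and
then $\beta'\uparrow\beta$. This gives $\limsup\av{\Phi_L(f)^2}\le W_0(f)$. By
polarization, all covariances in (ii) converge.

\paragraph{The Gaussian law and the susceptibility.}
Let $h=\omega/L^2>0$. We bound the cumulants by analyticity, as in~\cite{IS}. By
Lemma~\ref{LY}(a), the function $\log\av{e^{zh\pi(f(\cdot/L))}}$ is analytic and
$O(hL^d)$ in a fixed disc around $z=0$. Its Taylor expansion at
$z=L^{-(d+2)/2}/h$ gives
\[
\log\av{e^{\Phi_L(f)}}=\tfrac12\av{\Phi_L(f)^2}+O(L^{-(d-2)/2})
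\longrightarrow\tfrac12W_\omega(f).
\]

In zero field let $f\ge0$. Lemma~\ref{LY}(b) gives
$\limsup\av{e^{\Phi_L(f)}}\le e^{W_0(f)/2}$. By~\eqref{GKS}, every moment of
$\Phi_L(f)$ decreases with $h$. Hence
$\liminf\av{e^{\Phi_L(f)}}\ge e^{W_\omega(f)/2}$ for all $\omega>0$, and the
limit equals $e^{W_0(f)/2}$. So for finitely many nonnegative test functions,
the joint Laplace transform converges to the Gaussian one on an open orthant.
The variables are uniformly sub--Gaussian by Lemma~\ref{LY}(b), so this implies
convergence in law. Every $f$ is a difference of nonnegative functions, and
(ii) follows.

Finally, \eqref{DN} with $a=\delta_x$ and $b=\delta_y$ reads
$G_h^2\le G_\parallel\,(2M(h)^2+G_\parallel)$. By~\eqref{GG} and~\eqref{IR},
$G_\parallel(0,x)\to0$ uniformly in $h$, and any finite set of $x$ contributes
$O(1)$ to the sums. For $d=3$, Parseval's identity, Fatou's lemma and (i) give
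\[
\liminf_{h\downarrow0}\sqrt h\,\chi(h)\ge\frac1{2M^2}\int
\frac{M^4}{(M+\kappa\cdot\rho\kappa)^2}\frac{d^3\kappa}{(2\pi)^3}
=\frac{M^{3/2}}{16\pi\sqrt{\det\rho}} .
\]
This proves (iii) and completes the proof of Theorem~\ref{T2}. \qed

\section{Conclusions}

For the ferromagnetic $XY$ model with couplings~\eqref{J}, an exponent
$\lambda_\perp<2$ is impossible at every temperature below $T_c$. Apart from at
most countably many temperatures, the long--wave limit of the transverse field
exists and is Gaussian. The interaction enters it only through the magnetization
$M$ and the matrix $\rho$. The proof needs no reflection positivity, cubic
symmetry or small parameter. In three dimensions the susceptibility diverges at
these temperatures at least as $h^{-1/2}$, with at least the spin--wave amplitude.

The method has limits. It uses Ginibre's variables, and we have treated only
$n=2$ with spins of fixed length. We have not shown that $\mathcal N$ is empty.
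The results in zero field concern smeared fields rather than pointwise
asymptotics, and we have not proved the matching upper bound on the
susceptibility.

\end{document}
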